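\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cb}[1]{\|#1\|_{\mathrm{cb}}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\LIM}{\operatorname*{LIM}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}

\title[Cowling--Haagerup constants of Kac--Moody groups]{Cowling--Haagerup Constants of Kac--Moody Groups and Triangle Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Cowling and Haagerup computed the weak amenability constants of the rank one Lie groups and used them to distinguish the von Neumann algebras of lattices.
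We determine this constant, up to a bounded additive error, for groups acting on hyperbolic buildings of type $(4,4,4)$ and thickness $q+1$: it is $\sqrt{q/8}+O(1)$.
The same formula holds for an explicit family of two-dimensional hyperbolic groups.
The simple Kac--Moody lattices of this type have constant $q/8+O(\sqrt q)$, so their II$_1$ factors determine $\sqrt q$ up to a bounded error.
The proof bounds the constant of a group acting on a triangle complex, from above and from below, in terms of the vertex links.
\end{abstract}
\maketitle

\section{Introduction}

A discrete group is amenable when the constant function $1$ is a pointwise limit of finitely supported positive definite functions.
It is weakly amenable when $1$ is a pointwise limit of finitely supported functions whose completely bounded norms are at most some number $C$.
The infimum of these numbers is the Cowling--Haagerup constant $\Lambda(G)$.
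Much of the interest in this constant comes from the fact that it depends only on the von Neumann algebra of the group.
Cowling and Haagerup \cite{CH89} showed that it equals $2n-1$ for a lattice in $Sp(n,1)$, and so obtained an infinite family of pairwise non-isomorphic property (T) factors.

Since then many groups have been shown to have constant one.
Among them are the groups acting properly on finite dimensional CAT(0) cube complexes (Guentner and Higson \cite{GH10}, Mizuta \cite{Mi08}) and graph products of groups with constant one (Reckwerdt \cite{Re17}).
At the other extreme, the constant is infinite for lattices in simple Lie groups of higher rank (Haagerup \cite{Ha16}) and for cocompact lattices of $\widetilde A_2$-buildings (L\'ecureux, de la Salle and Witzel \cite{LSW24}).

Much less is known between these extremes; see the survey \cite{Ve24}.
Ozawa \cite{Oz08} proved that the constant of a hyperbolic group is finite, but his argument gives no lower bound.
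The computation of Cowling and Haagerup rests on harmonic analysis on nilpotent Lie groups.
To my knowledge, the finite values greater than one that have been computed all derive from $Sp(n,1)$ and $F_{4(-20)}$.

Groups acting on triangle complexes are a natural place to look for others.
By the work of Garland \cite{Ga73}, \.Zuk \cite{Zu96}, and Ballmann and \'Swi\k{a}tkowski \cite{BS97}, such a group has property (T) when the links of the vertices are good enough expanders.
We will see that the links also control $\Lambda$.
We attach two numbers to a triangle complex $X$ with three types of vertices (see Section 2.2).
The first, $\lambda(X)$, is the largest second eigenvalue of the random walk on a link.
The second, $\gamma(X)$, is a factorization norm of the adjacency matrices of the links, and is at most $\sqrt k$ when the links are $k$-regular.
Our main result is as follows.

\begin{theorem*}
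Let $X$ be a simply connected typed triangle complex whose links are $k$-regular and have girth at least $8$.
Let $G$ be a unimodular locally compact group acting geometrically on $X$ and preserving types. Then
$$\frac1{2\lambda(X)}-\frac16\ \le\ \Lambda(G)\ \le\ \frac{\gamma(X)}2+8 .$$
In particular, if the links are generalized quadrangles of order $(q,q)$, or $q$-regular induced subgraphs of such quadrangles, then
$$\sqrt{q/8}-\tfrac16\ \le\ \Lambda(G)\ \le\ \sqrt{q/8}+9 .$$
\end{theorem*}

The second statement applies, with $q=p$ an odd prime, to the hyperbolic groups
\begin{equation}\label{Hp}
H_p=\langle\, t,a,b \mid t^3,\ a^p,\ tat^{-1}b^{-1},\ [a,b,a],\ [a,b,b,a],\ [a,b,b,b]\,\rangle
\end{equation}
of Caprace, Conder, Kaluba and Witzel \cite{CCKW22}, after passing to a subgroup of index three.
Unlike the lattices in $Sp(n,1)$, these groups all act geometrically on spaces of dimension two.
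It also gives
$$\Lambda(\Gamma_q)=\frac q8+O(\sqrt q)$$
for the Kac--Moody lattices $\Gamma_q$ of type $(4,4,4)$ over $\F_q$.
For large $q$ these are finitely presented simple groups with property (T), by Caprace and R\'emy \cite{CR09}.
It follows that the factor $L(\Gamma_q)$ does not embed in $L(\Gamma_{q'})$ when $\sqrt q>\sqrt{q'}+26$.
We do not find the exact value of the constant, and so do not separate fields of nearby sizes.

The upper bound follows the scheme of Bo\.zejko and Picardello \cite{BP93}, which is also used in \cite{Mi08,Oz08,Re17}: bound the kernel $r^{d(x,y)}$, then truncate it using a polynomial bound on spheres.
The new point is an expansion of this kernel which loses only an additive constant.
The lower bound combines Garland's method, in the form of identities between averaging operators (compare Ozawa \cite{Oz16}), with the square summability of the increments of a bounded martingale.
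The resulting inequality plays the role of the trace class condition of Haagerup, Steenstrup and Szwarc \cite{HSS10} for radial kernels on trees.

Section 2 collects background and introduces the examples.
In Section 3 we describe the geodesics of a triangle complex and factor the kernels that record them.
Section 4 proves the lower bound, first for complexes without types, where the argument is short, and then for typed complexes, where it needs two further identities.
Section 5 proves the upper bound and the main theorem.

\section{Background}

\subsection{Completely bounded kernels and weak amenability}

A \textit{kernel} on a set $V$ is a function $\phi$ on $V\times V$.
Its \textit{cb-norm} $\cb{\phi}$ is the least $C$ for which there are maps $\alpha,\beta$ from $V$ to a Hilbert space with
$$\phi(x,y)=\langle\alpha(x),\beta(y)\rangle,\qquad \|\alpha(x)\|^2\le C,\qquad\|\beta(y)\|^2\le C .$$
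For a real kernel we take the Hilbert space to be real.
Taking tensor products shows that the cb-norm is submultiplicative for the pointwise product.
Taking direct sums shows the following. If $\phi_n(x,y)=\langle\alpha_n(x),\beta_n(y)\rangle$, and both $\sum_n\|\alpha_n(x)\|^2$ and $\sum_n\|\beta_n(x)\|^2$ are at most $C$ for every $x$, then $\cb{\sum_n\phi_n}\le C$.

Let $G$ be a second countable locally compact group.
Its \textit{Cowling--Haagerup constant} $\Lambda(G)$ is the infimum of the numbers $C$ for which there is a net of compactly supported functions $u_i$ in the Fourier algebra $A(G)$, converging to $1$ uniformly on compact sets, such that the kernels $u_i(h^{-1}g)$ have cb-norm at most $C$.
We need the following facts from \cite{CH89} and \cite{Ha16}.

\begin{proposition}\label{facts}
\leavevmode
\begin{enumerate}
\item[(i)] $\Lambda(G\times H)=\Lambda(G)\Lambda(H)$.
\item[(ii)] If $\Gamma$ is a lattice in $G$, then $\Lambda(\Gamma)=\Lambda(G)$.
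\item[(iii)] Let $\Gamma$ and $\Gamma'$ be discrete. If $L(\Gamma)$ is isomorphic to a von Neumann subalgebra of a corner of $M_n(L(\Gamma'))$, then $\Lambda(\Gamma)\le\Lambda(\Gamma')$.
\end{enumerate}
\end{proposition}

In the situation of (iii) we say that $L(\Gamma)$ \textit{embeds stably} in $L(\Gamma')$.

\subsection{Triangle complexes and their links}

By a \textit{triangle complex} we mean an infinite, connected, locally finite simplicial complex $X$ of dimension two.
We write $V$ for its vertex set and $d$ for the path metric of its $1$-skeleton.
The \textit{link} $\lk(v)$ is the graph on the neighbours of $v$ in which two vertices are joined when they span a triangle with $v$.
The links are all $k$-regular exactly when every edge lies in $k$ triangles.
We call $X$ \textit{typed} if each vertex has a type in $\mathbb Z/3$ and adjacent vertices have different types.
Each link is then bipartite, with one side for each of the two remaining types.

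A group $G$ acts \textit{geometrically} on $X$ if it acts by simplicial automorphisms, with compact open vertex stabilizers $G_v$ and finitely many orbits of vertices.
We fix a set $F$ of representatives for these orbits.
A kernel on $V$ has \textit{finite width} if it vanishes whenever $d(x,y)$ is large enough.

\begin{lemma}\label{kernels}
Suppose $G$ acts geometrically on $X$.
Then $\Lambda(G)$ is the infimum of the numbers $C$ for which there is a sequence of $G$-invariant real kernels on $V$, of finite width and cb-norm at most $C$, converging pointwise to $1$.
\end{lemma}

\begin{proof}
Given such a kernel $\phi$ and a vertex $o$, put $u(g)=\phi(go,o)$.
This is a finite linear combination of characteristic functions of cosets of $G_o$, so it lies in $A(G)$. Moreover $u(h^{-1}g)=\phi(go,ho)$ has cb-norm at most $\cb\phi$.

Conversely, let $u\in A(G)$ have compact support.
For $x=gv$ with $v\in F$, let $m_x$ be the normalized Haar measure on the coset $gG_v$. Put
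$$\phi(x,y)=\operatorname{Re}\iint u(h^{-1}g)\,dm_x(g)\,dm_y(h).$$
This kernel is invariant and has finite width.
It is an average of kernels of the form $\operatorname{Re}u(h_y^{-1}g_x)$, so its cb-norm is at most that of $u(h^{-1}g)$.
Both constructions preserve convergence to $1$, and sequences suffice because $V$ is countable.
\end{proof}

Let $Y$ be a finite graph with adjacency matrix $M$.
If $Y$ is $k$-regular and bipartite, let $\lambda(Y)$ be the norm of $M/k$ on the functions that have sum zero on each side.
The spectrum on this subspace is symmetric, so for $k\ge2$ the number $\lambda(Y)$ is the second largest eigenvalue of $M/k$.

Next, let $\gamma(Y)$ be the least $\gamma$ for which there are vectors $\xi_u,\eta_u$ in a Hilbert space such that $M(u,w)=\langle\xi_u,\eta_w\rangle$ and
\begin{equation}\label{gamma}
\Big\|\sum_{u\in\sigma}\xi_u\Big\|^2\le\gamma|\sigma|,\qquad
\Big\|\sum_{u\in\sigma}\eta_u\Big\|^2\le\gamma|\sigma|
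\end{equation}
whenever $\sigma$ is a vertex or an edge of $Y$.
We write $\lambda(X)$ and $\gamma(X)$ for the suprema of these numbers over the links of $X$.

We identify a \textit{generalized quadrangle} of order $(q,q)$, $q\geq2$, with its incidence graph.
This is a $(q+1)$-regular bipartite graph of diameter $4$ and girth $8$.
Its eigenvalues are $\pm(q+1)$, each with multiplicity one, together with $\pm\sqrt{2q}$ and $0$ (see \cite[1.2.2]{PT09}).

\begin{lemma}\label{local}
Let $Y$ be a finite $k$-regular bipartite graph, $k\ge2$. Then $\gamma(Y)\le\sqrt k$.
If $Y$ is an induced subgraph of a generalized quadrangle of order $(q,q)$, then
$$\lambda(Y)\le\frac{\sqrt{2q}}k\qquad\text{and}\qquad\gamma(Y)\le\frac{q+1}{\sqrt{2q}} .$$
\end{lemma}

\begin{proof}
Adjacent vertices have no common neighbour, so $\|M1_\sigma\|^2=k|\sigma|$ for a vertex or an edge $\sigma$.
The first claim follows by taking $\xi_u=k^{1/4}\delta_u$ and $\eta_u=k^{-1/4}M\delta_u$.
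The bound on $\lambda(Y)$ follows from the interlacing of eigenvalues.

Since $\gamma$ does not increase on passing to an induced subgraph, we may assume for the last claim that $Y$ is the whole quadrangle.
Take $\xi_u=|M|^{1/2}\delta_u$ and $\eta_u=\operatorname{sgn}(M)|M|^{1/2}\delta_u$.
Every nonzero eigenvalue of $M$ has modulus at least $\sqrt{2q}$, so $|M|\le M^2/\sqrt{2q}$.
Both squared norms in \eqref{gamma} are therefore at most $\|M1_\sigma\|^2/\sqrt{2q}=(q+1)|\sigma|/\sqrt{2q}$.
\end{proof}

We call $X$ \textit{quadrangular of order $q$} if it is simply connected and typed, and for some $k\in\{q,q+1\}$ every link is a $k$-regular induced subgraph of a generalized quadrangle of order $(q,q)$.

\subsection{Two families of groups}\label{examples}

Fix a $3\times3$ generalized Cartan matrix with $a_{ij}a_{ji}=2$ for all $i\ne j$.
Its Weyl group is the hyperbolic triangle group of type $(4,4,4)$.
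For a prime power $q\ge4$, let $\Gamma_q$ be the associated simply connected minimal split Kac--Moody group over $\F_q$, modulo its centre.
It acts on two buildings $X_+$ and $X_-$, preserving types and transitively on triangles.
These buildings are contractible triangle complexes whose links are generalized quadrangles of order $(q,q)$.

Let $G_\pm$ be the closure of $\Gamma_q$ in $\operatorname{Aut}(X_\pm)$.
By a theorem of R\'emy \cite{Re99}, $\Gamma_q$ is a lattice in $G_+\times G_-$.
In particular $G_+$ and $G_-$ are unimodular.
For large $q$ the group $\Gamma_q$ is finitely presented, simple, and has property (T).
We refer to \cite{CR09} for all of these facts.

For the second family, let $p$ be an odd prime and let $U$ be the unipotent radical of a Borel subgroup of $Sp_4(\F_p)$.
Consider the group $H_p$ of \eqref{Hp}, and the homomorphism onto $\mathbb Z/3$ which sends $t$ to $1$ and kills $a$ and $b$.
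Its kernel $H_p^0$ is the fundamental group of a triangle of groups \cite[Section 7]{CCKW22}.
The face group is trivial, each vertex group is $U$, and the two edge groups at a vertex are the simple root groups of $U$.

The group $U$ acts simply transitively on the flags of the symplectic quadrangle that are opposite to the standard flag.
For the standard opposite flag, the stabilizers of its point and of its line are the two simple root groups.
So the coset graph of $U$ with respect to these groups is the $p$-regular subgraph of the quadrangle induced on the points and lines opposite to those of the standard flag.
In particular it has girth at least $8$.
By the theorem of Gersten and Stallings \cite[II.12.28]{BH99} the triangle of groups is developable, and $H_p^0$ acts geometrically, preserving types, on a CAT($-1$) triangle complex with these links.
This complex is quadrangular of order $p$.

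\section{The geodesics of a triangle complex}

Throughout this section $X$ is a simply connected triangle complex whose links have girth at least $8$.
Fix a base vertex $o$ and call $|x|=d(o,x)$ the \textit{level} of $x$.
For the upper bound we need to understand the integer
$$J(x,y)=|x|+|y|-d(x,y).$$
In a tree it is twice the length of the common part of the geodesics from $o$ to $x$ and to $y$.
In $X$ there can be a short cut where these geodesics separate, and we will see that it has length at most two.

An edge is \textit{horizontal} if its endpoints have the same level.
A \textit{parent} of $v$ is a neighbour of level $|v|-1$.
The complex $X$ is systolic, so we may quote the following from Januszkiewicz and \'Swi\k{a}tkowski \cite[Sections 1 and 7]{JS06}; see also Chepoi \cite{Ch00}.

\begin{proposition}\label{systolic}
The complex $X$ is flag.
If all vertices of a simplex have the same level $n\ge1$, then their common parents form a nonempty simplex.
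\end{proposition}

Since $X$ has dimension two, a vertex other than $o$ has either one parent or two adjacent parents.
We call it \textit{single} or \textit{double} accordingly.
The endpoints of a horizontal edge have exactly one common parent, which we call the parent of the edge.

\begin{lemma}\label{horizontal}
\leavevmode
\begin{enumerate}
\item[(i)] A horizontal edge has at most one double endpoint.
\item[(ii)] A single vertex is joined by horizontal edges to at most one double vertex.
\item[(iii)] There is no cycle of three or four horizontal edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $c$ is a parent of two distinct double vertices $v_1,v_2$ of level $n$.
Let $c_i$ be the other parent of $v_i$, and let $b_i$ be the parent of the edge $cc_i$.
Both $b_1$ and $b_2$ are parents of $c$, so they are equal or adjacent.
Hence $v_1,c_1,b_1,b_2,c_2,v_2$ contains a path in $\lk(c)$ from $v_1$ to $v_2$, of length between $2$ and $5$, whose interior vertices have level less than $n$.

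If (i) fails for an edge $v_1v_2$, take $c$ to be the parent of that edge.
The edge completes our path to a cycle of length at most $6$ in $\lk(c)$.
If (ii) fails for a single vertex $u$ with double neighbours $v_1,v_2$, take $c$ to be the parent of $u$, which must be the parent of both edges $uv_i$.
Then $v_1,u,v_2$ completes our path to a cycle of length at most $7$.
Both conclusions contradict the hypothesis on the girth.

By (i) and (ii), a cycle as in (iii) has at most one double vertex.
Horizontal edges meeting at a single vertex have the same parent.
So all edges of the cycle have the same parent $c$, and the cycle lies in $\lk(c)$, which is impossible.
\end{proof}

Let $I_n(x)$ be the set of vertices of level $n$ that lie on some geodesic from $o$ to $x$.
It is empty for $n>|x|$.
For $1\le n\le|x|$, the set $I_{n-1}(x)$ consists of the parents of the vertices of $I_n(x)$.
Let $s_n(x)$ be the number of single vertices in $I_n(x)$.

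\begin{lemma}\label{interval}
For $0\le n\le|x|$ the set $I_n(x)$ is a vertex or an edge. For $1\le n\le |x|$,
$$s_n(x)=1+|I_n(x)|-|I_{n-1}(x)| .$$
\end{lemma}

\begin{proof}
We use downward induction, starting from $I_{|x|}(x)=\{x\}$.
If $I_n(x)$ is an edge, write it as $\{u,v\}$ with $u$ single, using Lemma \ref{horizontal}(i).
The parent of $u$ is then a parent of $v$.
So whether $I_n(x)$ is $\{v\}$ or $\{u,v\}$, the set $I_{n-1}(x)$ is the set of parents of $v$.
It is therefore a vertex or an edge, and $I_n(x)$ contains exactly $|I_{n-1}(x)|-1$ double vertices.
\end{proof}

Let $Z_n(x)$ be the set of double vertices in $I_n(x)$, and let $N_n(x)$ be the set of double vertices of level $n$ that have a neighbour in $I_n(x)$.
By Lemma \ref{horizontal}, each vertex of $N_n(x)$ has exactly one such neighbour, this neighbour is single, and $|N_n(x)|\le s_n(x)$. Hence
\begin{equation}\label{NZ}
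|N_n(x)|+|Z_n(x)|\le2 .
\end{equation}
Note also that every vertex of $N_n(x)$ has a parent in $I_{n-1}(x)$.

\begin{lemma}\label{distance}
Let $n\ge1$.
\begin{enumerate}
\item[(i)] $J(x,y)\ge2n-1$ if and only if some vertex of $I_n(x)$ is equal or adjacent to some vertex of $I_n(y)$.
\item[(ii)] $J(x,y)\ge2n$ if and only if $I_n(x)$ meets $I_n(y)$ or $N_{n+1}(x)$ meets $N_{n+1}(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A horizontal path of length $s$ from $I_m(x)$ to $I_m(y)$ shows that $J(x,y)\ge2m-s$. So the stated conditions are sufficient.

For the converse, choose a geodesic from $x$ to $y$ for which the sum of the levels of the vertices is minimal.
Suppose $u,v,w$ are consecutive on it, in either direction, and $u$ is a parent of $v$.
Then $w$ is not a parent of $v$, since $u$ and $w$ are not adjacent.
Nor is $vw$ horizontal: its parent would be equal or adjacent to $u$, and could replace $v$.
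So $|w|=|v|+1$.
It follows that the geodesic descends from $x$ to a vertex of $I_m(x)$ for some $m$, runs along $s\ge0$ horizontal edges to a vertex of $I_m(y)$, and ascends to $y$. Thus $J(x,y)=2m-s$.

An interior vertex of the horizontal part is double, since otherwise its parent could replace it.
By Lemma \ref{horizontal}(i), $s\le2$. There are three cases.
\begin{itemize}
\item If $s=0$, then $I_j(x)$ meets $I_j(y)$ for all $j\le m$.
\item If $s=1$, then $I_m(x)$ and $I_m(y)$ contain adjacent vertices. The parent of this edge shows that $I_j(x)$ meets $I_j(y)$ for all $j\le m-1$.
\item If $s=2$, then the middle vertex lies in $N_m(x)\cap N_m(y)$. Its parents give equal or adjacent vertices of $I_{m-1}(x)$ and $I_{m-1}(y)$, so $I_j(x)$ meets $I_j(y)$ for all $j\le m-2$.
\end{itemize}
In each case the condition in (i) holds whenever $2n-1\le 2m-s$, and the condition in (ii) holds whenever $2n\le 2m-s$.
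\end{proof}

Let $K_l$ be the characteristic function of the set of pairs with $J(x,y)\ge l$.
The next proposition isolates the one part of these kernels whose norm depends on the links.

\begin{proposition}\label{factor}
For $n\ge1$ we have $\cb{K_{2n}}\le11$ and $K_{2n-1}=T_n+R_n$, where $\cb{R_n}\le5$ and
$$T_n(x,y)=\langle\xi_n(x),\eta_n(y)\rangle,\qquad\|\xi_n(x)\|^2\le\gamma(X)s_n(x),\qquad\|\eta_n(y)\|^2\le\gamma(X)s_n(y).$$
All these kernels vanish unless $|x|\ge n$ and $|y|\ge n$.
\end{proposition}

\begin{proof}
As $J(x,y)\le2\min(|x|,|y|)$, we may restrict to vertices of level at least $n$ and extend everything by zero.
Write $\sigma=I_n(x)$ and $\tau=I_n(y)$, and let $m_n(x,y)$ be $1$ if they meet and $0$ otherwise.
Then $m_n$ is $|\sigma\cap\tau|$ minus the characteristic function of the event that $\sigma$ and $\tau$ are the same edge.
Hence $\cb{m_n}\le2+1=3$.

Let $e_n(x,y)$ be the number of pairs $(u,w)\in\sigma\times\tau$ with $u$ adjacent to $w$.
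By Lemma \ref{horizontal}(iii), $e_n\le1$ if $\sigma$ and $\tau$ are disjoint, and $e_n=|\sigma|+|\tau|-2$ if they meet.
So Lemma \ref{distance}(i) gives
$$K_{2n-1}=e_n+\Big(\big(\tfrac32-|\sigma|\big)+\big(\tfrac32-|\tau|\big)\Big)m_n .$$
The last term has cb-norm at most $3$.
Let $T_n$ count the adjacent pairs in which both vertices are single. Then
$$e_n(x,y)=T_n(x,y)+|N_n(x)\cap Z_n(y)|+|Z_n(x)\cap N_n(y)| .$$
By \eqref{NZ}, the sum of the last two terms has cb-norm at most $2$.
Hence $R_n=K_{2n-1}-T_n$ has cb-norm at most $5$.

For each vertex $c$ choose vectors $\xi^c_u,\eta^c_u$ as in \eqref{gamma} for the graph $\lk(c)$, using orthogonal Hilbert spaces for different $c$.
Let $\xi_n(x)$ be the sum of the vectors $\xi_u^{c(u)}$ over the single vertices $u\in I_n(x)$, where $c(u)$ is the parent of $u$. Define $\eta_n(y)$ in the same way.
Adjacent single vertices of level $n$ have the same parent and form an edge of its link.
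This gives both the formula for $T_n$ and the bounds on the norms.

It remains to treat $K_{2n}$.
Suppose that $\sigma$ and $\tau$ are disjoint.
We claim that $N_{n+1}(x)\cap N_{n+1}(y)$ has at most one element.
The parents of any element are the endpoints $c\in\sigma$ and $c'\in\tau$ of the unique edge from $\sigma$ to $\tau$.
Suppose $v_1\ne v_2$ are two elements, and let $u_i$ be the neighbour of $v_i$ in $I_{n+1}(x)$.
Then $u_1$ and $u_2$ are single with parent $c$. They are distinct by Lemma \ref{horizontal}(ii), hence adjacent.
So $u_1,v_1,c',v_2,u_2$ is a cycle of length $5$ in $\lk(c)$, a contradiction.
By the claim and Lemma \ref{distance}(ii),
$$K_{2n}(x,y)=m_n(x,y)+\big(1-m_n(x,y)\big)\,|N_{n+1}(x)\cap N_{n+1}(y)| ,$$
and so $\cb{K_{2n}}\le3+4\cdot2=11$.
\end{proof}

\section{Averaging kernels along a random walk}

In this section $X$ is a triangle complex with $k$-regular links, and $G$ is a unimodular group acting geometrically on it.
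We do not need $X$ to be simply connected, nor any condition on the girth.

The idea is as follows.
Average a kernel from an approximate identity over the endpoints of a random path of length $n$.
The result is close to $1$ for small $n$, and tends to $0$.
Replacing one side of a triangle by the other two changes $n$ by one, and the spectral gap of the links bounds the resulting change by $\lambda$ times a product of martingale increments.
The sum of these products is controlled by the cb-norm, which must therefore be large.

We first set up the averaging.
Let $h$ be a $G$-invariant function on tuples $\omega=(\omega_0,\dots,\omega_n)$ of vertices, supported on tuples of bounded diameter.
Since $G$ is unimodular, the Haar measure of the stabilizer $G_\omega$ depends only on the orbit of $\omega$. Counting the elements of each $G_v$-orbit gives
\begin{equation}\label{transport}
\sum_{v\in F}\frac1{\vol(G_v)}\sum_{\omega:\ \omega_j=v}h(\omega)=\sum_{\omega\bmod G}\frac{h(\omega)}{\vol(G_\omega)} .
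\end{equation}
In particular the left side does not depend on $j$. This is the mass transport principle.

Let $\pi$ be the probability measure on $F$ proportional to $\deg(v)/\vol(G_v)$.
Equation \eqref{transport} has three consequences for the laws of random tuples, taken modulo $G$.
\begin{enumerate}
\item[(M1)] Choose $v_j$ according to $\pi$, and obtain a path $(v_0,\dots,v_n)$ by running independent simple random walks from $v_j$ in both directions. The law of the path does not depend on $j$.
\item[(M2)] Choose $v$ according to $\pi$, then a uniform edge $vy$, then a uniform triangle $vyz$ on it. The law of $(v,y,z)$ is invariant under permutations.
\item[(M3)] Choose $v$ according to $\pi$, then a uniform edge $vc$, then two independent uniform triangles $vcy$ and $vcz$. The law of $(v,c,y,z)$ is invariant under exchanging $v$ and $c$.
\end{enumerate}
Indeed, apart from the factor $1/\vol(G_v)$ and a constant, the weights of these tuples are $\prod_{0<i<n}\deg(v_i)^{-1}$ (for $n\ge1$), $k^{-1}$ and $k^{-2}$ respectively.

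Let $P$ be the operator that averages a function over the neighbours of a vertex.
Fix a Banach limit $\LIM$. For a bounded real function $h$ on $V$, put
$$\E h=\LIM_n\sum_{v\in F}\pi(v)\,(P^nh)(v).$$
This functional is positive and unital, and $\E(Ph)=\E h$.
If $h$ is $G$-invariant, then $\E h=\sum_v\pi(v)h(v)$ by (M1).
For bounded maps $f,g$ from $V$ to a real Hilbert space, put
$$(f,g)=\E\langle f(\cdot),g(\cdot)\rangle,\qquad\|f\|^2=(f,f).$$
We give each link its uniform probability measure, and let $A_v$ be the adjacency operator of $\lk(v)$ divided by $k$.

Finally, let $\phi(x,y)=\langle\alpha(x),\beta(y)\rangle$ be a $G$-invariant kernel of finite width, with $\|\alpha(x)\|^2$ and $\|\beta(y)\|^2$ at most $C$.
For an operator $a$ given by an invariant matrix of finite width, put
$$[a]=\sum_{v\in F}\pi(v)\sum_ya(v,y)\phi(v,y).$$
Since $X$ is infinite and connected, $P^n(v,y)\to0$ for all $v$ and $y$. Therefore
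\begin{equation}\label{escape}
[P^n]\to0\quad\text{as }n\to\infty .
\end{equation}

\subsection{The untyped case}

The method is easiest to see when the links are far from being bipartite.

\begin{proposition}
Suppose that each $A_v$ has norm at most $\lambda$ on the functions of mean zero. Then $\Lambda(G)\ge1/(2\lambda)$.
\end{proposition}

\begin{proof}
Let $f_v$ be the restriction of $f$ to $\lk(v)$, minus its mean $Pf(v)$, and put $|f|^2=\E\|f_v\|^2$.
By Pythagoras' theorem and the invariance of $\E$ we have $\|f\|^2=\|Pf\|^2+|f|^2$.
Hence $\sum_n|P^nf|^2\le\|f\|^2$.

Take $f=P^n\alpha$ and $g=P^m\beta$. The kernel $\langle f(x),g(y)\rangle$ is invariant, so (M1) and (M2) give
$$\E\langle f_v,A_vg_v\rangle=(f,Pg)-(Pf,Pg)=[P^{n+m+1}]-[P^{n+m+2}] .$$
The left side is at most $\lambda|f|\,|g|$.
Sum over all $n\ge0$ and $m\in\{n,n+1\}$.
By \eqref{escape} the right sides add up to $[P]$, so the Cauchy--Schwarz inequality gives $[P]\le2\lambda C$.
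Along a sequence of kernels as in Lemma \ref{kernels} we have $[P]\to1$, and the result follows.
\end{proof}

\subsection{The typed case}

The links of a building are bipartite, so the last proposition says nothing about them.
We have to split off the eigenvalue $-1$, and this introduces an error term.
Two further identities will show that the error is of lower order.

Suppose now that $X$ is typed and that $G$ preserves types. Write $\lambda=\lambda(X)$.
For adjacent vertices, let $\varepsilon(v,u)=\pm1$ according as the type of $u$ is the type of $v$ plus or minus one.
Then $\varepsilon(u,v)=-\varepsilon(v,u)$, and in a triangle $vyz$ we have
\begin{equation}\label{signs}
\varepsilon(v,z)=-\varepsilon(v,y)=-\varepsilon(y,z).
\end{equation}
Define
$$Df(v)=\frac1{\deg(v)}\sum_{u\in\lk(v)}\varepsilon(v,u)f(u).$$
The two sides of a link have the same size, so $D1=0$, and the functions $1$ and $\varepsilon=\varepsilon(v,\cdot)$ on $\lk(v)$ are orthonormal.
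For a word $a$ in $P$ and $D$, let $a^*$ be the reversed word with each $D$ replaced by $-D$. By (M1),
\begin{equation}\label{adjoint}
(a\alpha,b\beta)=[a^*b]
\end{equation}
for all such words $a$ and $b$.

From now on $f_v$ denotes the part of $f|_{\lk(v)}$ that is orthogonal to both $1$ and $\varepsilon$:
$$f|_{\lk(v)}=Pf(v)+\varepsilon\,Df(v)+f_v .$$
Put $|f|^2=\E\|f_v\|^2$. Then $\|f\|^2=\|Pf\|^2+\|Df\|^2+|f|^2$. Iterating gives
\begin{equation}\label{var1}
\sum_{n\ge0}|P^nf|^2+\sum_{n\ge0}\|DP^nf\|^2\le\|f\|^2 .
\end{equation}
Applying \eqref{var1} once more, to each of the functions $DP^nf$, we get
\begin{equation}\label{var2}
\sum_{n\ge0}|P^nf|^2+\sum_{j\ge0}\sum_{n\ge0}|P^jDP^nf|^2\le\|f\|^2 .
\end{equation}

\begin{lemma}\label{three}
Let $a$ and $b$ be words in $P$ and $D$, and put $f=a\alpha$ and $g=b\beta$. Then
\begin{align*}
\big|[a^*(P-P^2-D^2)b]\big|&\le\lambda\,|f|\,|g|,\\
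\big|[a^*(D+PD+DP)b]\big|&\le\lambda\,|f|\,|g|,\\
\big|[a^*(DP-PD)b]\big|&\le\lambda^2|f|\,|g| .
\end{align*}
\end{lemma}

\begin{proof}
Let $S_v$ be multiplication by $\varepsilon$ on $\lk(v)$, and let $B_v$ be one of $A_v$, $A_vS_v$ and $A_v^2S_v$.
The operator $S_v$ exchanges $1$ and $\varepsilon$, while $A_v1=1$ and $A_v\varepsilon=-\varepsilon$.
So $B_v$ preserves the span of $1$ and $\varepsilon$ and its orthogonal complement.
On the complement its norm is at most $\lambda$, $\lambda$ and $\lambda^2$ respectively.
It is therefore enough to show that the three brackets are, up to sign, the numbers
$$\E\langle f_v,B_vg_v\rangle=\E\big\langle f|_{\lk(v)},B_v\,g|_{\lk(v)}\big\rangle-\E\big\langle Pf+\varepsilon Df,\ B_v(Pg+\varepsilon Dg)\big\rangle .$$
The kernel $\langle f(x),g(y)\rangle$ is invariant, so $\E$ may be computed here with the measure $\pi$.

For $B_v=A_v$, the first term is the expectation of $\langle f(y),g(z)\rangle$ over the random triangle of (M2). This is $(f,Pg)$.
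The term subtracted is $(Pf,Pg)-(Df,Dg)$.
By \eqref{adjoint} the difference is $[a^*(P-P^2-D^2)b]$.

For $B_v=A_vS_v$, the first term is the expectation of $\varepsilon(v,z)\langle f(y),g(z)\rangle$ over the same triangle.
By \eqref{signs} and (M2) this is $-(f,Dg)$.
The term subtracted is $(Pf,Dg)-(Df,Pg)$.
The difference is $-[a^*(D+PD+DP)b]$.

For $B_v=A_v^2S_v$, the first term is the expectation of $\varepsilon(v,z)\langle f(y),g(z)\rangle$ over the random tuple $(v,c,y,z)$ of (M3).
Here $\varepsilon(v,z)=-\varepsilon(v,c)$ changes sign when $v$ and $c$ are exchanged, so the expectation is zero.
The term subtracted is $(Pf,Dg)+(Df,Pg)$.
The difference is $[a^*(DP-PD)b]$.
\end{proof}

\begin{theorem}\label{lower}
Let $X$ be a typed triangle complex with $k$-regular links, and let $G$ be a unimodular group acting geometrically on $X$ and preserving types.
Then, with $\lambda=\lambda(X)$,
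$$\Lambda(G)\ \ge\ \frac1{2\lambda\sqrt{1+2\lambda/3}}\ \ge\ \frac1{2\lambda}-\frac16 .$$
\end{theorem}

\begin{proof}
Let $\phi_i=\langle\alpha_i,\beta_i\rangle$ be a sequence of kernels as in Lemma \ref{kernels}, with $\|\alpha_i(x)\|^2$ and $\|\beta_i(y)\|^2$ at most $C$.
Write $[\,\cdot\,]_i$ for the bracket associated with $\phi_i$.
For $s\ge1$ and a polynomial $a$ in $P$ and $D$, put
$$\ell_{i,s}(a)=\sum_{n\ge0}[P^naP^{n+s}]_i,\qquad\ell(a)=\LIM_s\LIM_i\ell_{i,s}(a).$$
We use this notation only when the series converges absolutely, with a bound independent of $i$ and $s$. On such polynomials $\ell$ is linear.

We first compute $\ell$ on the polynomials that we need.
By \eqref{adjoint},
$$[P^n(DP^jD)P^{n+s}]_i=-(DP^n\alpha_i,\,P^jDP^{n+s}\beta_i).$$
Since $P$ does not increase $\|\cdot\|$, inequality \eqref{var1} shows that the absolute values of these terms add up to at most $C$.
So we may define
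$$x_j=\ell(DP^jD),\qquad j\ge0 .$$
For $a=DP^jD$ we have $\ell_{i,s}(Pa)=\ell_{i,s-1}(a)-[aP^{s-1}]_i$ when $s\ge2$.
The last term tends to $0$ as $i\to\infty$, because $\phi_i\to1$ and $D1=0$.
Banach limits are shift invariant, so $\ell(PDP^jD)=x_j$.

The series for $P-P^2-D^2$ is admissible by Lemma \ref{three} and \eqref{var1}, and hence so is the series for $P-P^2$. By \eqref{escape},
$$\ell_{i,s}(P-P^2)+\ell_{i,s+1}(P-P^2)=[P^{s+1}]_i ,$$
which tends to $1$ as $i\to\infty$. Thus $\ell(P-P^2)=\frac12$. Altogether,
\begin{align*}
u&:=\ell(P-P^2-D^2)=\tfrac12-x_0,\\
v_j&:=\ell\big((D+PD+DP)P^jD\big)=2x_j+x_{j+1},\\
w_j&:=\ell\big((DP-PD)P^jD\big)=x_{j+1}-x_j .
\end{align*}

Next we estimate these numbers. Define $b,b_j\ge0$ by
$$b^2=\LIM_s\LIM_i\sum_n|P^{n+s}\beta_i|^2,\qquad b_j^2=\LIM_s\LIM_i\sum_n|P^jDP^{n+s}\beta_i|^2 .$$
Applying \eqref{var2} to finitely many $j$ at a time gives $b^2+\sum_jb_j^2\le C$.
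Also $\sum_n|P^n\alpha_i|^2\le C$.
Now apply Lemma \ref{three} with $f=P^n\alpha_i$, taking $g=P^{n+s}\beta_i$ in the first inequality and $g=P^jDP^{n+s}\beta_i$ in the other two.
The Cauchy--Schwarz inequality, for the sum over $n$ and for the two Banach limits, gives
$$|u|\le\lambda\sqrt C\,b,\qquad|v_j|\le\lambda\sqrt C\,b_j,\qquad|w_j|\le\lambda^2\sqrt C\,b_j .$$

In particular $3x_j=v_j-w_j$ tends to $0$. Moreover
$$v_jw_j=\tfrac32(x_{j+1}^2-x_j^2)-\tfrac12w_j^2 .$$
Summing over $j$, we obtain
$$\tfrac32x_0^2\ \le\ -\sum_jv_jw_j\ \le\ \lambda^3C\sum_jb_j^2 .$$
Therefore
$$\frac12=u+x_0\le\lambda\sqrt C\,\Big(b+\sqrt{2\lambda/3}\,\Big(\sum_jb_j^2\Big)^{1/2}\Big)\le\lambda C\sqrt{1+2\lambda/3} .$$
By Lemma \ref{kernels} this proves the first inequality.
The second follows from $(1+t)^{-1/2}\ge1-t/2$.
\end{proof}

\section{The main theorem}

We now return to the kernels of Section 3 and assemble them into an approximate identity.

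\begin{proposition}\label{upper}
Let $X$ be a simply connected triangle complex whose links have girth at least $8$, and write $\gamma=\gamma(X)$.
Let $\chi_R$ be the characteristic function of the pairs of vertices at distance $R$.
Then for $0<r<1$ and $R\ge0$,
$$\cb{r^{d}}\le\frac{\gamma+16}{1+r}\qquad\text{and}\qquad\cb{\chi_R}\le(4R+2)(2\gamma+11).$$
\end{proposition}

\begin{proof}
For an integer $J\ge0$ we have $r^{-J}=1+(1-r)\sum_{l=1}^Jr^{-l}$.
Take $J=J(x,y)$, multiply by $r^{|x|+|y|}$, and group the terms $l=2n-1$ and $l=2n$. This gives
$$r^{d(x,y)}=r^{|x|}r^{|y|}+(1-r)\sum_{n\ge1}r^{|x|-n}\,r^{|y|-n}\,\big(rT_n+rR_n+K_{2n}\big)(x,y).$$
Factor each term by Proposition \ref{factor} and take the direct sum.
We obtain $r^{d(x,y)}=\langle\alpha(x),\beta(y)\rangle$, where $\|\alpha(x)\|^2$ and $\|\beta(x)\|^2$ are both at most
\begin{equation}\label{cost}
r^{2|x|}+(1-r)\sum_{n=1}^{|x|}c_n\big(\gamma s_n(x)+16\big),\qquad c_n=r^{2(|x|-n)} .
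\end{equation}

Although $s_n(x)$ can be $2$, its weighted average is at most $1$.
Indeed, put $t_n=|I_n(x)|-1\ge0$, so that $t_0=t_{|x|}=0$.
By Lemma \ref{interval} and summation by parts,
$$\sum_{n=1}^{|x|}c_n\big(s_n(x)-1\big)=\sum_{n=1}^{|x|}c_n(t_n-t_{n-1})=\sum_{n=1}^{|x|-1}(c_n-c_{n+1})t_n\le0 .$$
Hence \eqref{cost} is at most
$$r^{2|x|}+\big(1-r^{2|x|}\big)\frac{\gamma+16}{1+r}\le\frac{\gamma+16}{1+r} ,$$
which proves the first bound.

For the second, note that $\cb{K_l}\le2\gamma+11$ for every integer $l$, since $K_l=1$ for $l\le0$.
We have $d(x,y)\le R$ if and only if $J(x,y)\ge|x|+|y|-R$, and in that case the levels of $x$ and $y$ differ by at most $R$. So
$$(\chi_0+\dots+\chi_R)(x,y)=\sum_{t=-R}^R\ \sum_{m\ge0}1_{\{|x|=m\}}\,1_{\{|y|=m+t\}}\,K_{2m+t-R}(x,y).$$
For fixed $t$, the terms of the inner sum occupy disjoint sets of rows and disjoint sets of columns.
The inner sum therefore has cb-norm at most $2\gamma+11$.
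Thus $\cb{\chi_0+\dots+\chi_R}\le(2R+1)(2\gamma+11)$, and the bound on $\chi_R$ follows by subtraction.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a simply connected typed triangle complex whose links are $k$-regular and have girth at least $8$.
Let $G$ be a unimodular group acting geometrically on $X$ and preserving types. Then
$$\frac1{2\lambda(X)}-\frac16\ \le\ \Lambda(G)\ \le\ \frac{\gamma(X)}2+8 .$$
If $X$ is quadrangular of order $q$, then
$$\sqrt{q/8}-\tfrac16\ \le\ \Lambda(G)\ \le\ \sqrt{q/8}+9 .$$
\end{theorem}

\begin{proof}
The lower bound in the first statement is Theorem \ref{lower}.
For the upper bound, choose $r_i\in(0,1)$ tending to $1$.
By Proposition \ref{upper} we can choose $M_i\ge i$ with $\sum_{R>M_i}r_i^R\cb{\chi_R}\le1/i$. The kernels
$$\phi_i=\sum_{R=0}^{M_i}r_i^R\chi_R$$
are $G$-invariant, have finite width, and converge pointwise to $1$. Moreover
$$\cb{\phi_i}\le\cb{r_i^d}+\frac1i\le\frac{\gamma(X)+16}{1+r_i}+\frac1i\ \longrightarrow\ \frac{\gamma(X)}2+8 .$$
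The upper bound now follows from Lemma \ref{kernels}.

If $X$ is quadrangular of order $q$, then $k\ge q\ge2$, and Lemma \ref{local} gives
$$\frac1{2\lambda(X)}\ge\frac q{2\sqrt{2q}}=\sqrt{q/8},\qquad\frac{\gamma(X)}2\le\frac{q+1}{2\sqrt{2q}}\le\sqrt{q/8}+\frac14 .$$
This proves the second statement.
\end{proof}

\begin{corollary}
Let $\Gamma_q$ and $H_p$ be the groups of Section \ref{examples}. Then
$$\big(\sqrt{q/8}-\tfrac16\big)^2\le\Lambda(\Gamma_q)\le\big(\sqrt{q/8}+9\big)^2
\quad\text{and}\quad
\sqrt{p/8}-\tfrac16\le\Lambda(H_p)\le\sqrt{p/8}+9 .$$
If $L(\Gamma_q)$ embeds stably in $L(\Gamma_{q'})$, then $\sqrt q\le\sqrt{q'}+26$, and the same holds for the groups $H_p$.
In particular, for a fixed prime $p$ and all sufficiently large $n$, the finitely presented simple Kazhdan groups $\Gamma_{p^n}$ have pairwise non-isomorphic \textup{II}$_1$ factors, even up to amplification.
\end{corollary}

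\begin{proof}
By Proposition \ref{facts}, $\Lambda(\Gamma_q)=\Lambda(G_+)\Lambda(G_-)$ and $\Lambda(H_p)=\Lambda(H_p^0)$.
Theorem \ref{main} applies to $G_+$, $G_-$ and $H_p^0$, which gives the bounds.
By Proposition \ref{facts}(iii), a stable embedding forces $\sqrt{q/8}-\frac16\le\sqrt{q'/8}+9$, and $\frac{55}6\sqrt8<26$.
Finally, $\sqrt{p^{n+1}}-\sqrt{p^n}>26$ for large $n$.
\end{proof}

\begin{remark}
When the links are not quadrangles, Theorem \ref{main} can still give the order of magnitude of the constant.
If they are Ramanujan graphs, so that $\lambda(X)\le2\sqrt{k-1}/k$, it gives
$$\frac{\sqrt k}4-\frac16\le\Lambda(G)\le\frac{\sqrt k}2+8 .$$
Some hypothesis on the girth is needed for the upper bound.
The links of an $\widetilde A_2$-building have girth $6$, and its cocompact lattices are not weakly amenable \cite{LSW24}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BS97} W. Ballmann and J. \'Swi\k{a}tkowski, \textit{On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes}, Geom. Funct. Anal. 7 (1997).

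\bibitem{BP93} M. Bo\.zejko and M. A. Picardello, \textit{Weakly amenable groups and amalgamated products}, Proc. Amer. Math. Soc. 117 (1993).

\bibitem{BH99} M. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CCKW22} P.-E. Caprace, M. Conder, M. Kaluba and S. Witzel, \textit{Hyperbolic generalized triangle groups, property (T) and finite simple quotients}, J. Lond. Math. Soc. 106 (2022); arXiv:2011.09276.

\bibitem{CR09} P.-E. Caprace and B. R\'emy, \textit{Simplicity and superrigidity of twin building lattices}, Invent. Math. 176 (2009); arXiv:math/0607664.

\bibitem{Ch00} V. Chepoi, \textit{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. 24 (2000).

\bibitem{CH89} M. Cowling and U. Haagerup, \textit{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. 96 (1989).

\bibitem{Ga73} H. Garland, \textit{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).

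\bibitem{GH10} E. Guentner and N. Higson, \textit{Weak amenability of CAT(0)-cubical groups}, Geom. Dedicata 148 (2010).

\bibitem{Ha16} U. Haagerup, \textit{Group $C^*$-algebras without the completely bounded approximation property}, J. Lie Theory 26 (2016).

\bibitem{HSS10} U. Haagerup, T. Steenstrup and R. Szwarc, \textit{Schur multipliers and spherical functions on homogeneous trees}, Internat. J. Math. 21 (2010).

\bibitem{JS06} T. Januszkiewicz and J. \'Swi\k{a}tkowski, \textit{Simplicial nonpositive curvature}, Publ. Math. IH\'ES 104 (2006).

\bibitem{LSW24} J. L\'ecureux, M. de la Salle and S. Witzel, \textit{Strong property (T), weak amenability and $\ell^p$-cohomology in $\widetilde A_2$-buildings}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem{Mi08} N. Mizuta, \textit{A Bo\.zejko--Picardello type inequality for finite-dimensional CAT(0) cube complexes}, J. Funct. Anal. 254 (2008).

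\bibitem{Oz08} N. Ozawa, \textit{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).

\bibitem{Oz16} N. Ozawa, \textit{Noncommutative real algebraic geometry of Kazhdan's property (T)}, J. Inst. Math. Jussieu 15 (2016).

\bibitem{PT09} S. E. Payne and J. A. Thas, \textit{Finite generalized quadrangles}, second edition, European Mathematical Society, 2009.

\bibitem{Re17} E. Reckwerdt, \textit{Weak amenability is stable under graph products}, J. Lond. Math. Soc. 96 (2017).

\bibitem{Re99} B. R\'emy, \textit{Construction de r\'eseaux en th\'eorie de Kac--Moody}, C. R. Acad. Sci. Paris S\'er. I Math. 329 (1999).

\bibitem{Ve24} I. Vergara, \textit{An invitation to weak amenability, after Cowling and Haagerup}, arXiv:2404.05513.

\bibitem{Zu96} A. \.Zuk, \textit{La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres}, C. R. Acad. Sci. Paris S\'er. I Math. 323 (1996).

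\end{thebibliography}
\end{document}
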